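\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\Rm}{\mathbb R^{n+1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[A Radon transform for Schr\"odinger operators]{A Radon transform for Schr\"odinger operators and the uncertainty principles of Beurling and Morgan}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Uncertainty principles, Schr\"odinger evolutions, Carleman inequalities}
\subjclass{Primary: 35B60. Secondary: 35Q41, 42A38}

\begin{abstract}
Let $V$ be a real bounded potential on $\Rn$. We construct a Radon transform which carries rapidly decaying solutions of $\partial_tu=i(\triangle u+V(x)u)$ to free waves on the line and preserves their decay. Consequently, beyond the exponent $4/3$, the decay rates which a nonzero solution can have at two times depend neither on $V$ nor on $n$. We also prove for these evolutions the Beurling--H\"ormander theorem with the exact weight $e^{|x||y|/2T}$, and Morgan's theorem with its original constant for all $1<p<2$. Both are sharp for every $V$. The construction rests on a Carleman inequality in the exterior of the light cone.
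\end{abstract}
\maketitle

\section{Introduction}

Let $u$ in $C([0,T],L^2(\Rn))$ be a solution to
\begin{equation}\label{E: eq}
\partial_tu=i\left(\triangle u+Vu\right),\quad\text{in }\Rn\times[0,T].
\end{equation}
When $V\equiv0$, $|u(x,T)|$ is a constant multiple of the modulus of the Fourier transform of $e^{i|\cdot|^2/4T}u(0)$ at the point $x/2T$. Thus, for $n=1$ and $V\equiv0$, the uncertainty principles of Hardy \cite{Har} (in its $L^2$ form), Morgan \cite{Mor} and Beurling--H\"ormander \cite{Hor} read as follows.
\vspace{0.1cm}

$(A')$ \emph{If $e^{|x|^2/\beta^2}u(0)$ and $e^{|x|^2/\alpha^2}u(T)$ are in $L^2$ and $T/\alpha\beta\ge1/4$, then $u\equiv0$.}
\vspace{0.1cm}

$(M')$ \emph{If $1<p<2$, $1/p+1/q=1$, $a,b>0$,
\begin{equation}\label{E: morgan}
\|e^{a^p|x|^p/p}u(0)\|_{L^2}+\|e^{b^q|x|^q/q}u(T)\|_{L^2}<+\infty
\end{equation}
and $2Tab>|\cos(p\pi/2)|^{1/p}$, then $u\equiv0$.}
\vspace{0.1cm}

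$(B')$ \emph{If
\begin{equation}\label{E: beurling}
\iint|u(x,0)|\,|u(y,T)|\,e^{|x||y|/2T}\,dx\,dy<+\infty,
\end{equation}
then $u\equiv0$.}
\vspace{0.1cm}

\noindent For free waves in higher dimensions see \cite{SST}, \cite{BR} and \cite{BDJ}.

Escauriaza, Kenig, Ponce and Vega set out to extend these statements to nonzero potentials; see the surveys \cite{EKPV12} and \cite{FM}. They proved $(A')$ with $T/\alpha\beta>1/4$ for a class of bounded potentials containing all real time-independent ones \cite{EKPV10}. For potentials which are small at infinity they proved $(M')$ with a larger, unspecified constant \cite{EKPV11}, and a limiting case $p=1$ is in \cite{KPV}. Their tool is the logarithmic convexity of weighted norms. With Cowling \cite{CEKPV} they used it to reach the end-point of Hardy's theorem for free waves. That paper also shows that $(B')$ implies the several forms of Hardy's theorem, but its method does not give $(B')$. As its authors point out, the classical proofs rely on the analyticity of the Fourier transform and do not carry over to evolutions with variable coefficients. We have not found in the literature a proof of $(B')$, or of $(M')$ with Morgan's constant, for a general class of nonzero potentials.

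Some restriction on $V$ is needed. There are bounded time-dependent potentials, complex \cite{EKPV10} or real and compactly supported \cite{FS}, for which $(A')$ fails at $T/\alpha\beta=1/4$. For $n=1$ these examples also violate $(B')$, by Young's inequality.

In this work we show that for time-independent potentials the classical theory survives. \emph{From now on $n\ge1$ and $V=V(x)$ is real-valued and bounded.} We assume no smallness, decay or regularity. Given a nondecreasing function $\Psi$, we say that $f$ \emph{decays at the rate $\Psi$} when
\[
\int_{|x|>r}|f|\,dx=O\bigl(e^{-c\Psi(cr)}\bigr)\ \text{ as }r\to+\infty,\ \text{ for every }0<c<1.
\]

\begin{theorem}\label{T: transfer}
Let $\Psi_0$, $\Psi_1$ be nondecreasing, with $\Psi_j(r)\ge r^p$ for large $r$ and some $p>4/3$. Then \eqref{E: eq} has a nonzero solution such that $u(0)$ and $u(T)$ decay at the rates $\Psi_0$ and $\Psi_1$ if and only if the same is true for $n=1$ and $V\equiv0$.
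\end{theorem}

The next result has no loss in the exponent and no a priori decay assumption.

\begin{theorem}\label{T: beurling}
A solution to \eqref{E: eq} which verifies \eqref{E: beurling} is identically zero. For every $V$, this becomes false when $1/2T$ is replaced in \eqref{E: beurling} by a smaller number.
\end{theorem}

Morgan's theorem holds in the whole range of exponents, including those not covered by Theorem \ref{T: transfer}.

\begin{theorem}\label{T: morgan}
Let $1<p<2$ and $1/p+1/q=1$. If $2Tab>|\cos(p\pi/2)|^{1/p}$, zero is the only solution to \eqref{E: eq} verifying \eqref{E: morgan}. If $2Tab<|\cos(p\pi/2)|^{1/p}$, there are nonzero ones, for every $V$.
\end{theorem}

These results come from a substitute for the plane waves $e^{ikx\cdot\vartheta}$, $|\vartheta|=1$. Write $H=-\triangle-V$, $k=\xi+i\eta$, $\jp{k}=(1+|k|^2)^{1/2}$ and
\[
\omega(r,\eta)=\min\{r^{4/3},\,r^2/\eta^2\}.
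\]

\begin{theorem}\label{T: regular}
Let $\phi_0$ be a polynomially bounded solution to $H\phi_0=0$ in $\Rn$. There are a constant $C$ and a function $\phi(x,k)$, entire in $k$, such that $H\phi=k^2\phi$, $\phi(\cdot,0)=\phi_0$ and
\begin{equation}\label{E: L2bound}
\|e^{-|\eta||x|-C\omega(|x|,\eta)}\phi(\cdot,k)\|_{L^2(\Rn)}\le C\jp{k}\jp{\eta}^{-1/2},\quad k\in\C.
\end{equation}
\end{theorem}

Thus $\phi(x,\cdot)$ has exponential type at most $|x|$. For $n=1$ it is the regular solution of Sturm--Liouville theory \cite{Mar}. For decaying potentials in $\R^3$, a regular solution was studied by Newton \cite{New} through scattering theory, which is not available for general bounded $V$. The exponent $4/3$ is the one in Meshkov's work \cite{Mes}.

Let us outline the argument. Set $\square=\triangle-\partial_s^2$. We construct a solution $w(x,s)$ to $\square w+Vw=0$ in $\Rm$ which equals $\phi_0(x)$ in the cone $s>|x|$ and vanishes in the cone $s<-|x|$. Then $\psi=\partial_sw$ is supported in $|s|\le|x|$, and $\phi$ is its Fourier transform in $s$. Formally,
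\[
f(s,t)=\int_{\Rn}u(x,t)\,\psi(x,s)\,dx
\]
solves $\partial_tf=i\partial_s^2f$, and $f(s,t)$ only involves the values of $u(t)$ in $|x|\ge|s|$. When $V\equiv0$ one may take $\psi=\delta(s-x\cdot\vartheta)$, which gives the reduction by the Radon transform in \cite{SST}. To reach solutions which decay slowly at one of the two times, we use a variant of $\psi$ adapted to high energies and pass to a subharmonic limit at infinity.

Several ideas are borrowed. Carleman weights depending on $|x|^2-s^2$ and vanishing on the light cone are used for other purposes by Alexakis and Shao \cite{AS}. Multiplying an entire function by its rotations is the device of \cite{Hor} and \cite{BDJ}. The nonzero solutions are built with the wave-equation functional calculus of \cite{CGT}. Entire generalized eigenfunctions were applied to two-time uniqueness on $\mathbb Z$ in \cite{JLMP}.

\section{A wave-equation approach}

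In the sequel $\|f\|$ is the $L^2(\Rn)$-norm, $M=\|V\|_{L^\infty}$, $u_0=u(0)$ and $u_1=u(T)=e^{-iTH}u_0$. The letters $C$, $c$, $N$ denote positive constants which may depend on $V$, $u$ and $\phi_0$. For $\Re z>0$ we set
\[
G_z(x)=(4\pi z)^{-n/2}e^{-|x|^2/4z},\qquad\tau(z)=|z|^2/\Re z.
\]
We use the interior elliptic estimate
\begin{equation}\label{E: elliptic}
|\phi(x)|+\delta|\nabla\phi(x)|\le C\delta^{-n/2}\|\phi\|_{L^2(B_\delta(x))},
\end{equation}
valid when $H\phi=E\phi$ and $\delta^2(1+|E|)\le1$. The first two lemmas collect standard facts.

\begin{lemma}\label{L: heat}
Let $\Re z>0$, $\lambda\ge0$ and $b=(|z|/\Re z)^{n/2}$. Then $e^{-zH}$ has a symmetric kernel, bounded in modulus by $be^{bM|z|}G_{\tau(z)}(x-y)$, and
\begin{align}
\|e^{\lambda|x|}e^{-\e H}f\|&\le C\e^{-n/4}e^{2\e\lambda^2}\|e^{\lambda|x|}f\|_{L^1},\quad0<\e\le2,\label{E: smoothing}\\
\|e^{\lambda|x|}e^{-zH}f\|&\le e^{M\Re z+\lambda^2\tau(z)}\|e^{\lambda|x|}f\|.\label{E: davies}
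\end{align}
If $H\phi=E\phi$ and $\chi\in C_0^\infty(\Rn)$, then
\begin{equation}\label{E: duhamel}
\chi\phi=e^{zE}e^{-zH}(\chi\phi)-z\int_0^1e^{\sigma zE}e^{-\sigma zH}[\triangle,\chi]\phi\,d\sigma.
\end{equation}
If in addition $|\phi|\le Ce^{C|x|^{4/3}}$, then $e^{-zH}\phi=e^{-zE}\phi$, where $e^{-zH}$ acts through its kernel.
\end{lemma}

\begin{proof}
Expand $e^{-zH}$ in its Duhamel series along the segment $[0,z]$. Since $|G_{\sigma z}|=bG_{\sigma\tau(z)}$ for $\sigma>0$, the kernel of the $j$th term is bounded by $b^{j+1}(M|z|)^jG_{\tau(z)}(x-y)/j!$. This gives the kernel bound, and \eqref{E: smoothing} follows from Young's inequality. If $v=e^{-\sigma zH}f$ and $\rho$ is bounded with $|\nabla\rho|\le\lambda$, then
\begin{align*}
\tfrac12\partial_\sigma\|e^\rho v\|^2&\le-\Re z\,\|e^\rho\nabla v\|^2+2\lambda|z|\|e^\rho\nabla v\|\|e^\rho v\|+M\Re z\,\|e^\rho v\|^2\\
&\le\left(M\Re z+\lambda^2\tau(z)\right)\|e^\rho v\|^2,
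\end{align*}
which gives \eqref{E: davies}. For \eqref{E: duhamel}, differentiate $e^{\sigma zE}e^{-\sigma zH}(\chi\phi)$ in $\sigma$. For the last claim, let $\chi$ increase to $1$ in \eqref{E: duhamel} and use \eqref{E: elliptic} and the kernel bound.
\end{proof}

\begin{lemma}\label{L: eigen}
Let $f\in L^2(\Rn)$ be nonzero, with $e^{|x|}f\in L^1(\Rn)$. There are $E\in\R$ and a polynomially bounded solution to $H\phi_0=E\phi_0$ such that $\int f\phi_0\,dx\ne0$.
\end{lemma}

\begin{proof}
We use Berezanskii's eigenfunction expansion \cite[Section C.5]{Sim}. It provides a measure $\mu$ on $\R$ and polynomially bounded solutions to $H\phi_{j,E}=E\phi_{j,E}$ such that $\|g\|^2=\int\sum_j|\int g\,\phi_{j,E}\,dx|^2d\mu(E)$ whenever $\jp{x}^ng\in L^2$. By \eqref{E: smoothing} this applies to $g=e^{-H}f\neq0$. Finally, $\int g\,\phi_{j,E}=e^{-E}\int f\phi_{j,E}$ by Lemma \ref{L: heat}.
\end{proof}

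Adding a constant to $V$ does not change $|u|$. So, when we apply Lemma \ref{L: eigen} to $u_0$, we always assume that
\begin{equation}\label{E: normalization}
H\phi_0=0,\qquad\int u_0\phi_0\,dx=1.
\end{equation}

We now state the Carleman inequality. Let $\mathcal D=\{(x,s):|s|<|x|\}$, $\varrho=(|x|^2-s^2)^{1/2}$ and $\gamma=\max\{128,M^2\}$. For $\kappa=0$ or $\kappa\ge1$, set
\[
\mathcal P=\square+V+\kappa^2,\qquad
\Omega=\begin{cases}\gamma(\varrho^{1/4}+\varrho^{4/3}),&\kappa=0,\\ \gamma(\varrho^{1/4}+\varrho^2/\kappa^2),&\kappa\ge1.\end{cases}
\]

\begin{lemma}\label{L: carleman}
Let $n\ge2$. For all $w\in C_0^\infty(\Rm)$,
\begin{equation}\label{E: carleman}
\int_{\mathcal D}\varrho^{-5/4}e^{2\Omega}|w|^2\,dx\,ds\le2\int_{\mathcal D}\varrho^{5/2}e^{2\Omega}|\mathcal Pw|^2\,dx\,ds.
\end{equation}
Consequently, if $g\in L^1_{loc}(\Rm)$ vanishes outside $\mathcal D$ and the right hand side below is finite, there is $W$, vanishing outside $\mathcal D$, such that $\mathcal PW=g$ in the sense of distributions in $\Rm$ and
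\begin{equation}\label{E: dual}
\int_{\mathcal D}\varrho^{-5/2}e^{-2\Omega}|W|^2\,dx\,ds\le2\int_{\mathcal D}\varrho^{5/4}e^{-2\Omega}|g|^2\,dx\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Write $(x,s)=e^\theta y$, with $y$ in the hyperboloid $\Sigma=\{\varrho=1\}$. Then
\[
dx\,ds=e^{(n+1)\theta}d\theta\,dy,\qquad\varrho^2\square=\partial_\theta^2+(n-1)\partial_\theta+\square_\Sigma,
\]
where $dy$ and $\square_\Sigma$ are the volume element and the wave operator of $\Sigma$. We only use that $\square_\Sigma$ is symmetric in $L^2(dy)$ and does not depend on $\theta$.

Assume first that $w\in C_0^\infty(\mathcal D)$. Put $\varphi(\theta)=\theta/4+\Omega$ and $f=e^{\varphi+(n-1)\theta/2}w$. Then
\[
e^{\varphi+(n-1)\theta/2}\varrho^2(\square+\kappa^2)w=\mathcal Sf+\mathcal Af,
\]
where
\[
\mathcal S=\partial_\theta^2+\varphi'^2+\square_\Sigma-\tfrac{(n-1)^2}4+\kappa^2e^{2\theta},\qquad\mathcal A=-2\varphi'\partial_\theta-\varphi''
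\]
are respectively symmetric and skew-symmetric in $L^2(d\theta\,dy)$. Their commutator is
\[
[\mathcal S,\mathcal A]=-4\partial_\theta\,\varphi''\partial_\theta+\mu,\qquad\mu=4\varphi'^2\varphi''-\varphi''''+4\kappa^2\varphi'\varrho^2.
\]
Since $\varphi''>0$, it follows that
\begin{equation}\label{E: commutator}
\int\mu\,\varrho^{-2}e^{2\varphi}|w|^2\,dx\,ds\le\int\varrho^2e^{2\varphi}|(\square+\kappa^2)w|^2\,dx\,ds.
\end{equation}

To bound $\mu$ from below, write $\Omega=a+b$ with $a=\gamma\varrho^{1/4}$. We have
\[
\varphi'\ge\tfrac{1+a}4+b,\qquad\varphi''\ge\tfrac a{16}+b,\qquad\varphi''''\le\tfrac a{256}+16b.
\]
In particular $a/256\le\varphi'^2\varphi''$. If $a\ge16$, then $\varphi'\ge4$ and $16b\le\varphi'^2\varphi''$. If $a<16$, then $\varrho<8^{-4}$ and $16b\le16a\varrho\le a/256$. In both cases $\varphi''''\le2\varphi'^2\varphi''$, so that
\[
\mu\ge\tfrac a{128}+2b^3+4\kappa^2b\varrho^2\ge\varrho^{1/4}+4M^2\varrho^4.
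\]
The last term absorbs the potential in \eqref{E: commutator}, and \eqref{E: carleman} follows.

For general $w$, apply this to $\chi(\theta-\log\e)w$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,+\infty)$. Since $\partial_\theta w=x\cdot\nabla w+s\partial_sw$ is bounded, the commutator of $\square$ with the cutoff, applied to $w$, is $O(\e^{-2})$. It is supported in a bounded part of $\{\varrho\le\e\}$, which has measure $O(\e^2)$. Its contribution to the right hand side of \eqref{E: carleman} is therefore $O(\e^{1/2})$, and we let $\e\to0$.

Finally, \eqref{E: carleman} shows that $\mathcal Pw|_{\mathcal D}\mapsto\int gw$ is a well defined bounded functional on a subspace of $L^2(\mathcal D,\varrho^{5/2}e^{2\Omega})$. The Hahn--Banach and Riesz theorems give $W$ verifying \eqref{E: dual} and $\int W\mathcal Pw=\int gw$ for all $w\in C_0^\infty(\Rm)$.
\end{proof}

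The following high energy version of Theorem \ref{T: regular} is needed in Section 3.

\begin{lemma}\label{L: shifted}
Let $\phi_0$ be as in Theorem \ref{T: regular}. For all large $\kappa$ there is $\phi_\kappa(x,k)$, entire in $k$, such that $H\phi_\kappa=(k^2+\kappa^2)\phi_\kappa$, $\phi_\kappa(\cdot,-i\kappa)=\phi_0$ and
\begin{equation}\label{E: shifted}
|\phi_\kappa|+|\nabla\phi_\kappa|\le C(\kappa+|k|)^Ne^{|\eta||x|+C(|x|^{1/4}+|x|^2/\kappa^2)},
\end{equation}
with $C$ and $N$ independent of $\kappa$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T: regular} and Lemma \ref{L: shifted}]
Assume first that $n\ge2$, and let $\kappa=0$ or $\kappa\ge1$. Take a smooth nondecreasing $Y$ with $Y=0$ on $(-\infty,0]$ and $Y=1$ on $[\frac12,+\infty)$. Set $\Theta=Y(s/|x|)$ and $w_0=e^{-\kappa s}\Theta\phi_0$. The function $\Theta$ is smooth away from the origin of $\Rm$ and homogeneous of degree zero, so it is in $W^{2,1}_{loc}(\Rm)$. Hence
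\[
g:=\mathcal Pw_0=e^{-\kappa s}\bigl(2\nabla\Theta\cdot\nabla\phi_0+(\square\Theta+2\kappa\partial_s\Theta)\phi_0\bigr).
\]
This function is supported in $0\le s\le|x|/2$, where $\varrho$ is comparable to $|x|$, and $|g|\le C\jp\kappa|x|^{-2}\jp{x}^N$ by \eqref{E: elliptic}. The right hand side of \eqref{E: dual} is thus at most
\[
C\jp\kappa^2\int_0^\infty r^{n-11/4}\jp{r}^{2N}e^{-r^{1/4}}\,dr\le C\jp\kappa^2.
\]
Let $W$ be given by Lemma \ref{L: carleman}. Then $\psi=(\partial_s+\kappa)(w_0-W)$ verifies $\mathcal P\psi=0$ and is supported in $|s|\le|x|$. Its Fourier transform in $s$,
\begin{equation}\label{E: phi}
\phi_0(x)\int_0^{1/2}Y'(\sigma)e^{(ik-\kappa)\sigma|x|}\,d\sigma-(\kappa-ik)\int_{-|x|}^{|x|}e^{iks}W(x,s)\,ds,
\end{equation}
is our $\phi$ when $\kappa=0$ and our $\phi_\kappa$ when $\kappa\ge1$. It is entire in $k$, it solves the eigenvalue equation with energy $k^2+\kappa^2$, and it equals $\phi_0$ at $k=-i\kappa$.

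Put $r=|x|$. The first term in \eqref{E: phi} is bounded by $e^{|\eta|r/2}|\phi_0|$. Since $|\eta|r+\omega(r,\eta)\ge r^{4/3}$, it verifies \eqref{E: L2bound}. By Cauchy--Schwarz and \eqref{E: dual}, the last integral in \eqref{E: phi} is at most $I^{1/2}W_*(x)$, where $\|W_*\|\le C\jp\kappa$ and
\[
I=\int_{-r}^r\varrho^{5/2}e^{2\Omega+2|\eta||s|}\,ds.
\]
Let $\kappa=0$ and $\delta=r-|s|$. Then $\varrho\le r$ and $\varrho^2\le2r\delta$. Because $(r\delta)^{2/3}=(|\eta|\delta)^{2/3}(r/|\eta|)^{2/3}$, Young's inequality gives
\[
\varrho^{5/2}e^{2\Omega}\le Ce^{C\varrho^{4/3}}\le Ce^{|\eta|\delta+C\omega(r,\eta)}.
\]
Therefore
\[
I\le C\min\{r,|\eta|^{-1}\}e^{2|\eta|r+C\omega(r,\eta)}\le C\jp\eta^{-1}e^{2|\eta|r+C\omega(r,\eta)},
\]
with a larger $C$ in the last expression, and \eqref{E: L2bound} follows. When $\kappa\ge1$, we use instead that $I\le Ce^{2|\eta|r+C(r^{1/4}+r^2/\kappa^2)}$. Together with \eqref{E: elliptic} on balls of radius $c/(\kappa+|k|)$, this gives \eqref{E: shifted}.

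When $n=1$, take the solution with energy $\zeta^2=k^2+\kappa^2$ which has the same Cauchy data as $\phi_0$ at $x=0$. It is entire in $k$. By its Volterra equation and Gronwall's lemma, it is bounded by $Ce^{(|\operatorname{Im}\zeta|+C/\jp\zeta)|x|}$. For $\kappa=0$ we have $|x|/\jp\eta\le C(1+\omega(|x|,\eta))$. So, for $C$ large, the left hand side of \eqref{E: L2bound} is at most $C\|e^{-|x|/\jp\eta}\|\le C\jp\eta^{1/2}$, and \eqref{E: L2bound} holds. For large $\kappa$ we have $|\operatorname{Im}\zeta|\le|\eta|$, and if $|\zeta|\le\kappa/2$, then $|\eta|\ge\sqrt3\kappa/2\ge|\operatorname{Im}\zeta|+C$. The solution is thus bounded by $Ce^{|\eta||x|+C|x|/\kappa}$, which implies \eqref{E: shifted}.
\end{proof}

From \eqref{E: L2bound} and \eqref{E: elliptic} we get the pointwise bound
\begin{equation}\label{E: pointwise}
|\phi(x,k)|\le C\jp{k}^Ne^{|\eta||x|+C\omega(|x|,\eta)}.
\end{equation}
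Assume that $u\not\equiv0$ and that $e^{|x|^p}u_j\in L^1$ for $j=0,1$ and some $p>4/3$. Take $\phi_0$ as in \eqref{E: normalization} and define the entire functions
\[
F_j(k)=\int u_j(x)\phi(x,k)\,dx,\quad j=0,1.
\]
Integrate the identity $e^{-H}u_1=e^{-(1+iT)H}u_0$ against $\phi$. Lemma \ref{L: heat} and Fubini's theorem give
\begin{equation}\label{E: F}
F_1(k)=e^{-iTk^2}F_0(k),\qquad F_0(0)=1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T: transfer}]
Let $u$ be a nonzero solution with the stated decay. Take $\chi\in C_0^\infty(-1,1)$ with integral one, write $\widetilde\chi(k)=\int e^{iks}\chi(s)\,ds$ and set
\[
f_j(s)=\frac1{2\pi}\int_\R e^{-iks}\,\widetilde\chi(k)F_j(k)\,dk.
\]
By \eqref{E: F}, $f_0\ne0$ and $f_1=e^{iT\partial_s^2}f_0$. By \eqref{E: pointwise} and the Paley--Wiener theorem, $\int_\R e^{-iks}\widetilde\chi(k)\phi(x,k)\,dk$ is bounded by $Ce^{C|x|^{4/3}}$ and vanishes for $|s|>|x|+1$. Thus,
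\[
|f_j(s)|\le C\int_{|x|\ge|s|-1}|u_j|\,e^{C|x|^{4/3}}\,dx.
\]
Summing over unit shells and using that $p>4/3$, we see that $f_j$ decays at the rate $\Psi_j$.

Conversely, let $f_0\neq0$ and $f_1=e^{iT\partial_s^2}f_0$ be exponentially decaying in $L^1(\R)$. After a translation we may assume that $f_0$ is not odd. Then $c_j(k)=\int f_j(s)\cos(ks)\,ds$ are nonzero real-analytic functions and $c_1=e^{-iTk^2}c_0$. Choose $\mu\ge M$ such that $c_0(\sqrt{E+\mu})\ne0$ at some point $E$ of the spectrum of $H$. Then there is $v\in C_0^\infty(\Rn)$ with $u_0:=c_0(\sqrt{H+\mu})v\ne0$, and the corresponding solution verifies
\[
u_j=e^{ij\mu T}\int f_j(s)\cos(s\sqrt{H+\mu})v\,ds,\quad j=0,1.
\]
If $v$ is supported in $B_{r_0}$, finite speed of propagation gives
\begin{equation}\label{E: converse}
\|u_j\|_{L^2(|x|>r)}\le\|v\|\int_{|s|>r-r_0}|f_j(s)|\,ds.
\end{equation}
Hence $u_j$ decays at the rate $\Psi_j$ when $f_j$ does.
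\end{proof}

\begin{remark}\label{R: sharp}
The construction of \eqref{E: converse} did not use that $p>4/3$. When $2Tab<|\cos(p\pi/2)|^{1/p}$, there is a nonzero free wave on the line such that $e^{a^p|s|^p/p}f_0$ and $e^{b^q|s|^q/q}f_1$ are integrable \cite{Mor}, \cite{BDJ}. Applied with slightly larger $a$ and $b$, this and \eqref{E: converse} prove the second half of Theorem \ref{T: morgan}. The Gaussian free wave with $|f_0|=|f_1|=e^{-s^2/4T}$ proves the second half of Theorem \ref{T: beurling}.
\end{remark}

\section{The theorems of Morgan and Beurling--H\"ormander and related issues}

By rescaling we assume that $T=1/2$, so that $|e^{-iTk^2}|=e^{\xi\eta}$. Since $V$ is real, $\overline u(T-t)$ also solves \eqref{E: eq}, and we may exchange the roles of $u_0$ and $u_1$. For $u\not\equiv0$, define the convex increasing functions
\[
\Phi_j(r)=\log\int|u_j(x)|\,e^{r|x|}\,dx,\quad r\ge0.
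\]
When one of the $u_j$ decays slowly, $F_j$ may be undefined. The next lemma provides a replacement.

\begin{lemma}\label{L: limit}
Let $u\not\equiv0$. Assume that $\Phi_0$ is finite everywhere and that $e^{\Psi(|x|)}u_1\in L^1$, where $\Psi:[0,+\infty)\to\R$ is convex and nondecreasing. Let $K=K_\nu\to+\infty$ and $m=m_\nu$ verify $cK\le m\le K^p$ for some $p<2$. Suppose that, for all $r\ge0$,
\[
\limsup_{\nu\to\infty}\Phi_0(Kr)/m\le\Phi_\infty(r),\qquad\lim_{\nu\to\infty}\Psi(Kr)/m=\Psi_\infty(r),
\]
with $\Phi_\infty$ and $\Psi_\infty$ finite and continuous. Then there is a subharmonic function $h$ in $\C$ such that
\begin{equation}\label{E: h}
h(0)\ge0,\qquad h(\xi+i\eta)\le\Phi_\infty(|\eta|),\qquad h(\xi)\le-\Psi_\infty(|\xi|)\ \text{ for real }\xi\ne0.
\end{equation}
\end{lemma}

\begin{proof}
Take $\phi_0$ as in \eqref{E: normalization} and set
\[
\ell=\log K,\qquad\e=\frac m{K^2\ell},\qquad R=K\ell^2,\qquad\kappa=K^{3/4}.
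\]
Let $\chi$ be a standard cutoff, equal to $1$ in $B_R$ and supported in $B_{2R}$. Define
\[
v=e^{-\e H}u_0,\qquad F(k)=\int v\,\chi\,\phi_\kappa(\cdot,k)\,dx,\qquad h_\nu(k)=\tfrac1m\log|F(Kk)|.
\]
The terms $o(m)$ below are uniform when $k/K$ stays in a bounded set. We have $\e K^2=o(m)$, $|\log\e|=o(m)$ and $R^{1/4}+R^2/\kappa^2=o(m)$. Thus \eqref{E: shifted} gives
\begin{equation}\label{E: ball}
|\phi_\kappa|+|\nabla\phi_\kappa|\le e^{|\eta||x|+o(m)},\quad\text{in }B_{2R},
\end{equation}
and \eqref{E: smoothing} shows that $|F(k)|\le e^{\Phi_0(|\eta|)+o(m)}$. Also $F(-i\kappa)=\int v\chi\phi_0\to1$, because $v\to u_0$ in $L^2$ while $e^{|x|}v$ stays bounded in $L^1$.

The subharmonic functions $h_\nu$ are therefore bounded above on compact sets, uniformly in $\nu$, and $h_\nu(-i\kappa/K)\to0$ with $\kappa/K\to0$. By the compactness theorem for subharmonic functions and Hartogs' lemma \cite[Theorem 4.1.9]{Hor1}, a subsequence converges in $L^1_{loc}$ to a subharmonic function $h$ with $h(0)\ge0$. Clearly $h\le\Phi_\infty(|\eta|)$.

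To prove the last inequality in \eqref{E: h}, fix $\xi_0>0$ and let $\lambda\ge0$ be the right derivative of $\Psi$ at $K\xi_0$. By convexity,
\[
\lambda=O(m/K),\qquad\Phi_1(\lambda)\le C+\lambda K\xi_0-\Psi(K\xi_0).
\]
Let $k=\pm(K\xi+i\lambda)$ with $0\le\xi\le2\xi_0$, $E=k^2+\kappa^2$ and $z=\e+iT$. Then $e^{-zH}v=e^{-2\e H}u_1$ and $\Re(zE)=-K\xi\lambda+o(m)$. Integrating \eqref{E: duhamel} against $v$, we obtain
\[
F(k)=e^{zE}\int(e^{-2\e H}u_1)\,\chi\phi_\kappa\,dx-z\int_0^1e^{\sigma zE}\int(e^{-\sigma zH}v)\,[\triangle,\chi]\phi_\kappa\,dx\,d\sigma.
\]
By \eqref{E: ball} and \eqref{E: smoothing}, the first term is at most $e^{-K\xi\lambda+\Phi_1(\lambda)+o(m)}$.

In the second term, $[\triangle,\chi]\phi_\kappa$ is supported in $R\le|x|\le2R$ and has norm at most $e^{Cm\ell^2}$. For large $\nu$ we have $\tau(\sigma z)\le1/\e$ and $\e R/2\le K$. So \eqref{E: davies}, with the weight $e^{\e R|x|/2}$, gives
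\[
\|e^{-\sigma zH}v\|_{L^2(|x|\ge R)}\le Ce^{-\e R^2/4}\|e^{K|x|}v\|\le e^{-m\ell^3/4+Cm}.
\]
The second term is thus at most $e^{-m\ell^3/5}$. Altogether, when $|\xi-\xi_0|\le\delta<\xi_0$,
\[
h_\nu(\xi+i\lambda/K)\le-\Psi_\infty(\xi_0)+C\delta+o(1).
\]

Since $\lambda/K\to0$, the functions $h_\nu(\cdot+i\lambda/K)$ also converge to $h$ in $L^1_{loc}$. Apply the maximum principle to them in the upper and lower halves of the disc $|k-\xi_0|<\delta$, and pass to the limit. We get $h\le-\Psi_\infty(\xi_0)+C\delta+C_\delta\varpi$ almost everywhere in the disc, where $\varpi$ is, in each half, the harmonic measure of the semicircle. As $\varpi$ tends to zero at $\xi_0$, the mean value inequality gives $h(\xi_0)\le-\Psi_\infty(\xi_0)+C\delta$. Now let $\delta\to0$. The same argument applies at $-\xi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: morgan}]
By Remark \ref{R: sharp} only uniqueness remains. Exchange the two times, and assume that $u\not\equiv0$ and $ab>|\cos(p\pi/2)|^{1/p}$. Decreasing $a$ slightly, we have $e^{a^p|x|^p/p}u_1\in L^1$, while $\Phi_0(r)\le(1+o(1))r^p/(pb^p)$. Lemma \ref{L: limit} with $m=K^p$ gives a subharmonic $h\not\equiv-\infty$ with
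\[
h\le A|\eta|^p\ \text{ in }\C,\qquad h(\xi)\le-B|\xi|^p\ \text{ on }\R,\qquad A=\frac1{pb^p},\quad B=\frac{a^p}p.
\]
By hypothesis, $d=(B-A|\cos(p\pi/2)|)/\sin(p\pi/2)$ is positive. The Phragm\'en--Lindel\"of principle in each of the two upper quadrants gives
\[
h(ire^{i\vartheta})\le r^p\left(A\cos p\vartheta-d\sin p|\vartheta|\right),\quad|\vartheta|\le\pi/2.
\]
Applying it again in the sector $|\vartheta|\le\vartheta_0<\pi/2p$, we find there that
\[
h(ire^{i\vartheta})\le(A-d\tan p\vartheta_0)\,r^p\cos p\vartheta.
\]
Letting $\vartheta_0\to\pi/2p$, we get $h=-\infty$ in an open sector, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: beurling}]
Assume that $u\not\equiv0$. The condition \eqref{E: beurling} says that
\begin{equation}\label{E: hyp}
\int|u_1|\,e^{\Phi_0(|x|)}\,dx=\int|u_0|\,e^{\Phi_1(|x|)}\,dx<+\infty.
\end{equation}

\emph{Step 1. For every $p<2$ and $j=0,1$, $\Phi_j(r)\ge r^p$ for large $r$.}

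Otherwise we may assume that $\Phi_0(r_\nu)\le r_\nu^{p_0}$ for some $r_\nu\to+\infty$ and $1<p_0<2$. In particular $\Phi_0$ is finite everywhere. Also $\Phi_0(r)\ge cr$ for $r\ge r_*>0$. Fix $p\in(p_0,2)$ and put $\delta_\nu=r_\nu^{(p_0-p)/2}$, so that $\Phi_0(r_\nu)\le\delta_\nu^2r_\nu^p$. For large $\nu$, let $K$ be the last point of $[r_*,r_\nu]$ at which $\Phi_0(K)=\delta_\nu K^p$, and let $m=\Phi_0(K)$. Then $cK\le m\le\delta_\nu K^p$, and hence $K\to+\infty$. From $m\le\Phi_0(r_\nu)$ we get $r_\nu/K\ge\delta_\nu^{-1/p}\to+\infty$. Moreover,
\[
\Phi_0(Kr)\le mr^p,\quad\text{when }1\le r\le r_\nu/K.
\]
A subsequence of the convex increasing functions $\Phi_0(K\cdot)/m$ thus converges locally uniformly to some $\Phi_\infty$, with $\Phi_\infty(0)=0$, $\Phi_\infty(1)=1$ and $\Phi_\infty(r)\le1+r^p$.

By \eqref{E: hyp}, Lemma \ref{L: limit} applies with $\Psi=\Phi_0$ and $\Psi_\infty=\Phi_\infty$. The subharmonic function $h(k)+h(ik)$ is nonpositive on both axes and has order less than $2$. By the Phragm\'en--Lindel\"of principle it is bounded above, and hence constant. Then $h$ is harmonic, and its growth forces it to be affine. This contradicts $h(0)\ge0$ and $h(\pm1)\le-1$.

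\emph{Step 2. The function $F_0$ has finitely many zeros.}

By Step 1 and \eqref{E: hyp}, $e^{|x|^p}u_j\in L^1$ for all $p<2$. So \eqref{E: F} holds, $\Phi_j(r)\le C_\delta\jp{r}^{2+\delta}$ for all $\delta>0$, and $\Phi_j'(r)\le C\jp{r}^2$. We claim that
\begin{equation}\label{E: Fbound}
|F_j(k)|\le C\jp{k}^Ne^{\Phi_j(|\eta|)+L(|\eta|)},
\end{equation}
where we may take $L(r)=C_\delta\jp{r}^\delta$ for any $\delta>0$. Indeed, use \eqref{E: pointwise}. Where $|x|\le\jp\eta^{1+\delta/2}$ we have $\omega\le C\jp\eta^\delta$, and elsewhere $|\eta||x|+C\omega\le|x|^p+C$ for some $p<2$. If
\begin{equation}\label{E: gaussian}
e^{c|x|^2}u_j\in L^1\ \text{ for }j=0,1\text{ and some }c>0,
\end{equation}
splitting instead at a large multiple of $\jp\eta$ gives \eqref{E: Fbound} with $L=0$.

Suppose that $F_0$ has infinitely many zeros. Let $P$ be a polynomial of degree at least $N+2$ which divides $F_0$, and set
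\[
f_j(s)=\frac1{2\pi}\int_\R e^{-iks}\frac{F_j(k)}{P(k)}\,dk,\qquad J(\zeta)=\int_\R e^{-i\zeta s+is^2/2}f_0(s)\,ds.
\]
Shifting the contour, we get $|f_j(s)|\le Ce^{-r|s|+\Phi_j(r)+L(r)}$ for all $r\ge0$. Because $f_1=e^{iT\partial_s^2}f_0$, $f_1(s)$ is a constant multiple of $e^{is^2/2}J(s)$. Use the bound for $f_1$ with $r=\Phi_0'(|s|)$; for this $r$, convexity and \eqref{E: hyp} give $\Phi_1(r)\le C+r|s|-\Phi_0(|s|)$. Use the bound for $f_0$ with $r=t+\jp{t}^{-2}$, $t=|\operatorname{Im}\zeta|$. We obtain, for $s\in\R$ and $\zeta\in\C$,
\begin{equation}\label{E: J}
|J(s)|\le Ce^{-\Phi_0(|s|)+L(C\jp{s}^2)},\qquad|J(\zeta)|\le C\jp{t}^2e^{\Phi_0(t)+L(t+1)}.
\end{equation}
In particular $J\not\equiv0$ is entire of order at most $2$, and for all real $\alpha$,
\begin{equation}\label{E: rotation}
|J(\zeta)J(e^{i\alpha}\zeta)|\le C\jp\zeta^2e^{2L(C\jp\zeta^2)},\quad\text{when }\zeta\in\R\cup e^{-i\alpha}\R.
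\end{equation}
If $\alpha\in(0,\pi)$ and $\alpha\ne\pi/2$, these two lines bound two opposite sectors of opening less than $\pi/2$. For $\delta<1/2$, the Phragm\'en--Lindel\"of principle extends \eqref{E: rotation} to these sectors, with larger constants which do not depend on $\alpha$. Letting $\alpha$ tend to $\pi/2$ from both sides, we cover the four quadrants. Hence $J(\zeta)J(i\zeta)$ has order zero, and it is a polynomial when \eqref{E: gaussian} holds.

By Hadamard's theorem, $J=e^Q\Pi$, where $Q$ is a polynomial of degree at most $2$ and $\Pi$ is a canonical product of order zero. By the minimum modulus theorem \cite[\S8.71]{Tit}, $|\Pi(\zeta)|\ge e^{-|\zeta|}$ for large $\zeta$ outside a family of discs whose radii have a finite sum. Step 1 and the first bound in \eqref{E: J} then show that $\Re Q(s)=-c_0s^2+O(|s|)$ with $c_0>0$, and that $\Phi_0(s)\le2c_0s^2$ for large $s$. Since $\Re Q(it)=c_0t^2+O(t)$, the second bound shows that $\Phi_0(t)\ge c_0t^2/2$ for large $t$. (The monotonicity of $\Phi_0$ takes care of the exceptional discs.)

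The upper bound for $\Phi_0$ gives \eqref{E: gaussian} for $u_0$, and the lower bound and \eqref{E: hyp} give it for $u_1$. So $J(\zeta)J(i\zeta)$ is a polynomial and $\Pi$ is a polynomial. Then $f_1$ and its Fourier transform $F_1/P$ are polynomials times Gaussians, and $F_0$ has finitely many zeros, a contradiction.

\emph{Step 3. Conclusion.}

By \eqref{E: Fbound}, $F_0$ has order at most $2$. Step 2 and \eqref{E: F} give
\[
F_j(k)=P(k)e^{-z_jk^2+dk},\qquad z_1=z_0+iT,
\]
for some polynomial $P\ne0$ and $z_0,d\in\C$. Both $F_j$ are polynomially bounded on every horizontal line. This forces $\Re z_0>0$, because otherwise $z_0=z_1=0$. Put $\tau_j=\tau(z_j)$. From $|z_0||z_1|\ge|\operatorname{Im}(\overline z_0z_1)|=T\Re z_0$ we get $\tau_0\tau_1\ge1/4$.

Fix $j$ and a large $t>0$. Let $k=\pm it\,\overline z_j/\Re z_j$, with the sign chosen so that $\Re(dk)\ge0$. Then $|\eta|=t$, $|k|\le Ct$, $\Re(z_jk^2)=-\tau_jt^2$ and
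\begin{equation}\label{E: lower}
|F_j(k)|\ge ce^{\tau_jt^2}.
\end{equation}
Together with \eqref{E: Fbound} and \eqref{E: hyp}, this gives \eqref{E: gaussian}. It then follows from \eqref{E: pointwise} that, for a large fixed $C_0$, the regions $|x|<t/C_0$ and $|x|>C_0t$ contribute $o(e^{\tau_jt^2})$ to $F_j(k)$.

In the remaining region we improve \eqref{E: pointwise}. By Lemma \ref{L: heat}, $\phi=e^{z_jk^2}e^{-z_jH}\phi$. The kernel bound, Cauchy--Schwarz and \eqref{E: L2bound} give
\[
|\phi(x,k)|^2\le Ct\,e^{-2\tau_jt^2}\int e^{-|x-y|^2/2\tau_j+2t|y|+C|y|^2/t^2}\,dy.
\]
Write $x=r\vartheta_0$ and $y=\rho\vartheta$ with $|\vartheta_0|=|\vartheta|=1$, so that $|x-y|^2=(\rho-r)^2+r\rho|\vartheta-\vartheta_0|^2$. The integration in $\vartheta$ yields a factor at most $C(r\rho)^{-(n-1)/2}$. Completing the square in $\rho$, we find that when $t/C_0\le r\le C_0t$,
\[
|\phi(x,k)|^2\le Ct\,e^{2tr}\int_0^\infty\left(\frac\rho r\right)^{\frac{n-1}2}e^{-(\rho-r-2\tau_jt)^2/2\tau_j+C\rho^2/t^2}\,d\rho\le Ct\,e^{2tr}.
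\]
This and \eqref{E: lower} show that
\begin{equation}\label{E: final}
e^{\Phi_j(t)}\ge c\jp{t}^{-1/2}e^{\tau_jt^2},\quad\text{for }t\ge0\text{ and }j=0,1.
\end{equation}

Since $\tau_0\ge1/4\tau_1$, the case $j=0$ and \eqref{E: hyp} imply that $\jp{x}^{-1/2}e^{|x|^2/4\tau_1}u_1$ is integrable. Therefore,
\[
\int_1^\infty e^{\Phi_1(t)-\tau_1t^2}\frac{dt}{\sqrt t}=\int|u_1|\,e^{|x|^2/4\tau_1}\int_1^\infty e^{-\tau_1(t-|x|/2\tau_1)^2}\frac{dt}{\sqrt t}\,dx<+\infty.
\]
But by \eqref{E: final} with $j=1$, the left hand side is at least $c\int_1^\infty dt/t$. This contradiction and Remark \ref{R: sharp} complete the proof.
\end{proof}

\begin{remark}
For $n=1$, Theorem \ref{T: beurling} is exactly $(B')$. For $n\ge2$, it extends the form of Beurling's theorem due to Bagchi and Ray \cite{BR}. For free waves, $|x||y|$ may be replaced by $|x\cdot y|$ \cite{BDJ}. We do not know whether this is possible for every bounded $V$, because the support condition $|s|\le|x|$ does not distinguish directions. We also leave open the case of equality in Theorem \ref{T: morgan}, and whether $4/3$ can be lowered in Theorem \ref{T: transfer}.
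\end{remark}

\end{document}
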